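\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
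\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}

\begin{document}

\title{On the jumping fibers of scrolls}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E30, 14N30, 14D06}
\keywords{Scrolls, Mori contractions of maximal length, jumping fibers}

\begin{abstract}
Let $\varphi:X\to Y$ be an adjunction theoretic scroll, or more generally a fibration of maximal length, from a smooth projective $n$-fold to a normal $m$-fold. We determine the local structure of $\varphi$ when $n=2m-2$, the borderline case in which the fiber dimension can jump. The base is smooth, there are finitely many jumping fibers, and along each of them $\varphi$ is formally isomorphic to one of three explicit models, with central fiber $\PP^{m-1}$, $\Gr(2,m)$ or $\PP^{m-1}\times\PP^{m-2}$. We assume neither global generation of the polarization nor a bound on the fiber dimension. It follows that the base of any scroll of relative dimension $d$ is smooth in codimension $d+2$.
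\end{abstract}

\maketitle

\section{Introduction}

Let $\varphi:X\to Y$ be a surjective morphism with connected fibers from a smooth projective variety of dimension $n$ to a normal projective variety of dimension $m$, and assume that $d:=n-m\geq 1$. Given an ample line bundle $L$ on $X$, one calls $(X,L)$ a {\it scroll} over $Y$ if
$$K_X+(d+1)L=\varphi^*H$$
for an ample line bundle $H$ on $Y$. Scrolls are among the basic outputs of adjunction theory, see \cite{BS95}. We will work with a wider class of morphisms, whose definition does not involve $L$. We say that $\varphi$ is a {\it fibration of maximal length} if $-K_X$ is $\varphi$-ample and
$$-K_X\cdot C\geq d+1\quad\textrm{for every rational curve $C$ contracted by $\varphi$.}$$
Besides scrolls, this includes the elementary contractions of fiber type studied by H\"oring and Novelli in \cite{HN13}.

The general fiber of such a morphism is $\PP^d$. By results of Fujita \cite{Fuj87} and H\"oring--Novelli, $Y$ is smooth and $\varphi$ is a $\PP^d$-bundle away from the {\it jumping locus}
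$$J:=\{y\in Y\mid \dim\varphi^{-1}(y)>d\}.$$
Beltrametti and Sommese conjectured that $J$ is empty for a scroll with $n\geq 2m-1$ (\cite[Conjecture 14.1.10]{BS95}), and this conjecture was extended to contractions of maximal length in \cite[\S 1.3]{HN13}. For very ample $L$ and $n\geq 2m$ it is a theorem of Wi\'sniewski \cite{Wis91b}; see also \cite{Ein85}, and \cite{BSW92,Tir10} for bases of small dimension. As soon as $n=2m-2$, jumping fibers do exist. This leads to the problem, raised for contractions of maximal length in \cite[\S 1.3]{HN13}, of describing them: {\it which varieties occur as jumping fibers, and can $Y$ be singular below them?}

The existing answers concern small jumps or small dimension. Scrolls whose fibers have dimension at most $d+1$ are described by Andreatta, Ballico and Wi\'sniewski \cite{ABW93,BW96}. Isolated two-dimensional fibers of contractions from fourfolds to threefolds were classified by Kachi \cite{Kac97} and Andreatta--Wi\'sniewski \cite{AW98}. The main tool in this circle of ideas is relative base point freeness, which is not available when the jump is large.

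In this article we solve the problem for $n=2m-2$, in all dimensions. To state the result we need three models. Let $V$ be a vector space of dimension $m\geq 3$, and let $\cS\subset V\otimes\cO$ be the tautological subbundle on the Grassmannian $\Gr(c,V)$ of $c$-dimensional subspaces. Consider the natural morphisms
\begin{enumerate}
\item[(I)] $\Tot(\cS)\to V$ for $c=m-1$, with central fiber $\PP^{m-1}$;
\item[(II)] $\Tot(\cS)\to V$ for $c=2$, with central fiber $\Gr(2,m)$;
\item[(III)] $\Bl_0V\times\PP^{m-2}\to V$, with central fiber $\PP^{m-1}\times\PP^{m-2}$.
\end{enumerate}
Each of them is a $\PP^{m-2}$-bundle over $V\setminus\{0\}$, and its anticanonical bundle is $m-1$ times a relatively very ample line bundle. Each of them compactifies to a scroll over $\PP^m$. The models (I) and (II) coincide when $m=3$.

\begin{introthm}\label{main}
Let $\varphi:X\to Y$ be a fibration of maximal length with $n\geq 2m-2$. Then $Y$ is smooth and $J$ is finite. If $y\in J$, then $n=2m-2$, and the formal completion of $\varphi$ over $y$ is isomorphic to the formal completion over $0$ of one of the models {\rm (I), (II), (III)}.
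\end{introthm}

The jump in the fiber dimension is $d$ in (II) and $d+1$ in (III), so these fibers are in general outside the range of \cite{ABW93,BW96}. The Grassmannian of lines also appears in Sato's classification of embedded manifolds swept out by linear spaces of half the dimension \cite{Sat97}. In our situation, however, the fiber is not known in advance to be smooth or irreducible, and the projective spaces covering it are not known to be embedded.

The classification proceeds by induction on $m$, and it requires knowing that $J=\emptyset$ for $n\geq 2m-1$. This is the conjectural statement recalled above, and we establish it along the way. Cutting by hyperplanes, we obtain information with no restriction on $n$ and $m$.

\begin{introcor}\label{corb}
Let $\varphi:X\to Y$ be any fibration of maximal length. Then:
\begin{enumerate}
\item The singular locus of $Y$ has codimension at least $d+3$.
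\item Every component of $J$ has codimension at least $d+2$. Over a general point of a component of codimension $d+2$, the fiber is $\PP^{d+1}$, $\Gr(2,d+2)$ or $\PP^{d+1}\times\PP^d$.
\end{enumerate}
\end{introcor}

The smoothness of the base can fail for $n=2m-3$:

\begin{example}
The lines on a smooth quadric $Q\subset\PP^4$ are parametrized by $\PP^3$, and the tautological rank two bundle $\cS$ on this $\PP^3$ has determinant $\cO(-2)$. The fivefold $X=\PP(\cS\oplus\cO)$ maps onto the cone $Y\subset\PP^5$ over $Q$. Modulo line bundles from $Y$, the anticanonical bundle of $X$ is the pullback of $\cO_{\PP^3}(2)$. Thus $X$ is a scroll with $d=1$ over a singular fourfold.
\end{example}

H\"oring and Novelli expect that a contraction of maximal length is always a scroll locally over the base (\cite[\S 5]{HN13}). We confirm this in our range.

\begin{introcor}\label{corc}
Let $\varphi$ be a fibration of maximal length with $n\geq 2m-2$. Then, analytically locally over $Y$, there is a line bundle $L$ such that $K_X+(d+1)L$ is trivial. If $(X,L)$ is a scroll over $Y$, then $L$ is $\varphi$-very ample.
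\end{introcor}

The proof starts from the projective bundle $X'\to Y'$ birational to $\varphi$ constructed in \cite{HN13}. A comparison of discrepancies shows that $X'\to X$ is an ordinary blow-up along a whole fiber of this bundle. Chern classes then leave two possibilities for the normal bundle of a jumping fiber along that projective space. The main step is to pass from this generic information to the entire jumping fiber, which we do by constructing a formal multisection of $\varphi$ transversal to it.

Sect.~\ref{prelim} collects the known results that we use. In Sect.~\ref{geom} we study a jumping fiber near a general projective space contained in it. Sect.~\ref{key} contains the construction of the multisection and the resulting smooth model of $Y$. Theorem~\ref{main} and its corollaries are proved in Sect.~\ref{final}.

All varieties are irreducible and defined over $\CC$. A $\PP^d$-bundle is understood to be locally trivial in the analytic topology. For a vector bundle $N$, we write $\PP(N)$ for the bundle of lines in $N$ and $\Tot(N)$ for its total space. Pullbacks are often written as restrictions.

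\section{Preliminaries and an overview of fibrations of maximal length}\label{prelim}

\subsection{Projective bundle models}
We rely on the following characterizations of projective space, in the form given in \cite[Theorem 1.1 and \S 2]{HN13}.

\begin{theorem}[\cite{CMS02,Keb02}]\label{cms}
Let $M$ be a normal projective variety of dimension $r$.
\begin{enumerate}
\item If $M$ is a Fano manifold and $-K_M\cdot C\geq r+1$ for all rational curves $C$, then $M\cong\PP^r$.
\item Let $\mathcal H$ be a component of the space of rational curves on $M$, whose members have minimal degree with respect to an ample divisor. Then $\dim\mathcal H\leq 2r-2$. If equality holds, then $M\cong\PP^r$ and $\mathcal H$ is the family of lines.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Propositions 3.1 and 3.5]{HN13}}]\label{hn}
Let $\pi:X'\to Y'$ be an equidimensional projective morphism of normal quasi-projective varieties with general fiber $\PP^d$. Assume that there is a $\pi$-ample Cartier divisor whose degree on every contracted rational curve is at least its degree on a line of the general fiber. Then all fibers of $\pi$ are irreducible and generically reduced. If $Y'$ is smooth, then $\pi$ is a $\PP^d$-bundle.
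\end{theorem}

We will combine this with a standard observation:
\begin{equation}\label{smoothbase}
\textrm{if $\pi^{-1}(z)$ meets the smooth locus of $X'$, then $Y'$ is smooth at $z$.}
\end{equation}
Indeed, both $X'$ and the fiber are smooth at a general point of the fiber. A transversal slice at that point is unramified over the normal variety $Y'$ and has the same dimension, hence it is \'etale over $Y'$.

From now on $\varphi:X\to Y$ is a fibration of maximal length. By Theorem~\ref{cms}(1), Theorem~\ref{hn} and \eqref{smoothbase}, the variety $Y\setminus J$ is smooth and $\varphi$ is a $\PP^d$-bundle over it.

\begin{definition}
Let $Y'\to Y$ be a projective birational morphism with $Y'$ normal. Let $X'$ be the normalization of the component of $X\times_YY'$ dominating $X$, with projections $\mu:X'\to X$ and $\pi:X'\to Y'$. We call $Y'$ {\it admissible} if $\pi$ is equidimensional. We write $P_z:=\pi^{-1}(z)$ for $z\in Y'$.
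\end{definition}

Admissible models exist by flattening, and a model dominating an admissible one is admissible. The morphism $\mu$ is birational and is finite on each $P_z$. So Theorem~\ref{hn} applies to every admissible model, with the divisor $-\mu^*K_X$. If $Y'$ is smooth and admissible, then $P_z\cong\PP^d$ for all $z$. A line in $P_z$ has anticanonical degree $d+1$, and hence maps birationally to a curve of minimal degree in a fiber of $\varphi$. Applying Theorem~\ref{cms}(2) to the normalization of $\mu(P_z)$, we see that $P_z\to\mu(P_z)$ is the normalization map.

\subsection{Formal extensions}
The next lemma is the usual obstruction argument for formal neighborhoods, which goes back to Grauert \cite{Gra62}.

\begin{lemma}\label{formal}
Let $F\subset X$ be a smooth locally closed subvariety with normal bundle $N$, and let $\Lambda\to F$ be a morphism from a smooth projective variety. Assume that
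$$H^1(\Lambda,T_F\otimes\Sym^iN^*|_\Lambda)=H^1(\Lambda,N\otimes\Sym^iN^*|_\Lambda)=0\quad\textrm{for all }i\geq1.$$
Then $\Lambda\to F$ extends to a morphism from the completion of $\Tot(N|_\Lambda)$ along its zero section to $X$, inducing the identity of $N|_\Lambda$ on normal bundles.
\end{lemma}

\begin{proof}
The first vanishing for $i=1$ gives a splitting of $T_X|_\Lambda\to N|_\Lambda$. This defines the morphism on the first infinitesimal neighborhood. Since $X$ is smooth, the obstructions to extending it to higher neighborhoods lie in the groups $H^1(\Lambda,T_X\otimes\Sym^iN^*|_\Lambda)$, which vanish.
\end{proof}

\section{Geometry of jumping fibers}\label{geom}

In this section we assume that $J$ is finite and that the relative Picard number $\rho(X/Y)$ is one. We fix $y\in J$, and write $F=\bigcup F_i$ for the decomposition of $\varphi^{-1}(y)_{\rm red}$ into irreducible components. Let $w_i$ be the restriction to $\CC(Y)$ of the valuation $\ord_{F_i}$. We order these valuations by their values on $\cO_{Y,y}$, and choose the indices so that
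\begin{equation}\label{minimal}
w:=w_1\textrm{ is minimal among the }w_i.
\end{equation}
Write $\dim F_1=d+j$ and $\operatorname{codim}_XF_1=k+1$, so that
$$j+k=m-1.$$

\subsection{The blow-up of a component}
A nontrivial restriction of a divisorial valuation to a subfield is a multiple of a divisorial valuation (\cite[Lemma 4.1]{BHJ17}). Hence $w$ is a multiple of $\ord_Z$, for a prime divisor $Z$ on some smooth admissible model $Y'$. Set $D:=\pi^{-1}(Z)$.

\begin{lemma}\label{gauss}
We have $\ord_D=\ord_{F_1}$. In particular $w=\ord_Z$.
\end{lemma}

\begin{proof}
Let $A_X$ and $A_{X'}$ denote log discrepancies, and put $v=\ord_{F_1}$. The center of $v$ on $X'$ is contained in $D$ and dominates $Z$. Thus $F_1\subseteq\mu(D)\subseteq F$, which forces $\mu(D)=F_1$. Since $\mu$ is an isomorphism over the generic point of $Y$, we have $K_{X'/X}=(A_X(D)-1)D$ over a neighborhood of the generic point of $Z$. Therefore
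$$k+1=A_X(v)=A_{X'}(v)+(A_X(D)-1)\,v(D)\geq A_X(D).$$
On the other hand, let $\widetilde X$ be the blow-up of $X$ along $F_1$ near its generic point, with exceptional divisor $\widetilde D$. Then $A_X(D)=A_{\widetilde X}(D)+k\ord_D(\widetilde D)$, and $\ord_D(\widetilde D)\geq1$. It follows that $A_{\widetilde X}(D)=1$, so the center of $\ord_D$ on $\widetilde X$ is a divisor, namely $\widetilde D$.
\end{proof}

This is a statement about the generic point of $D$. It propagates along entire fibers of $\pi$:

\begin{lemma}\label{rank}
Let $U'\subseteq Y'$ be an open set such that $Z^\circ:=Z\cap U'$ is nonempty and smooth, and $\mu$ is \'etale on $\pi^{-1}(U'\setminus Z)$. Put $U:=\pi^{-1}(U')$ and $D^\circ:=D\cap U$. Then $\mu|_{D^\circ}$ has constant rank, so near any $p\in D^\circ$ it is a submersion onto a smooth analytic branch $\Sigma_p$ of $F_1$. Near $p$, the map $\mu$ lifts to a local isomorphism to the blow-up of $X$ along $\Sigma_p$.
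\end{lemma}

\begin{proof}
The cokernel $\mathcal C$ of $T_U\to\mu^*T_X$ has projective dimension at most one and is supported on $D^\circ$. It is therefore zero or Cohen--Macaulay of dimension $n-1$. By Lemma~\ref{gauss}, at the generic point of $D$ it is a free $\cO_D$-module of rank $k$. As $\mathcal C$ has no embedded points, it is an $\cO_{D^\circ}$-module everywhere. Being Cohen--Macaulay on the smooth variety $D^\circ$, it is locally free of rank $k$.

The kernel of $d\mu$ along $D^\circ$ is thus a subbundle of $T_U|_{D^\circ}$ of rank $k$. It is contained in $T_{D^\circ}$ generically, hence everywhere. This gives the first assertion. It also shows that $d\mu(T_pU)$ is not contained in the tangent space of $\Sigma_p$, so the equations of $\Sigma_p$ generate the ideal of $D$ at $p$. Hence $\mu$ lifts to the blow-up. The lift is a local isomorphism because $K_{U/X}=kD^\circ$.
\end{proof}

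\begin{proposition}\label{smooth}
After shrinking $U'$, the set $F^\circ:=\mu(D^\circ)$ is a smooth open subset of $F$.
\end{proposition}

\begin{proof}
We may assume that $Z^\circ$ is defined by a function $t$, and that each $F_i$ meets $\mu(P_z)$ either for all $z\in Z^\circ$ or for none. Suppose that $F_i$ is of the first kind, and let $0\neq f\in\cO_{Y,y}$. Choose $z\in Z^\circ$ at which $f/t^{w(f)}$ is a unit, and $p\in P_z$ with $\mu(p)\in F_i$. Then
$$w_i(f)\leq\mult_{\mu(p)}(\varphi^*f)\leq\mult_p(\pi^*f)=w(f).$$
By \eqref{minimal} we get $w_i=w$.

Choose $f_0,\dots,f_r\in\cO_{Y,y}$ with the same value $w(f_l)=e_0>0$, such that the restrictions of the $f_l/f_0$ to $Z$ generate $\CC(Z)$. Shrinking $U'$, we arrange that
\begin{equation}\label{embed}
\textrm{$f_0/t^{e_0}$ is a unit on $U'$, and the functions $f_l/f_0$ embed $Z^\circ$.}
\end{equation}
Let $p\in D^\circ$ and $x=\mu(p)$, and let $N_x$ be the normal space of $\Sigma_p$ at $x$. By the previous paragraph, each $\varphi^*f_l$ has multiplicity at least $e_0$ at all points of $F$ near $x$. Its derivatives of order $e_0-1$ therefore vanish on $F$ near $x$, and its Taylor term of degree $e_0$ at $x$ is a form $g_l$ on $N_x$.

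Lemma~\ref{rank} identifies the fiber of $\mu|_{D^\circ}$ near $p$ with an open subset of $\PP(N_x)$. On this subset, $[g_0:\dots:g_r]$ is the composition of $\pi$ with the embedding \eqref{embed}. It has finite fibers, since $\mu$ is finite on each $P_z$. So the $g_l$ are not all invariant under translation by a common nonzero vector of $N_x$. Equivalently, their derivatives of order $e_0-1$ span $N_x^*$. We have found $k+1$ functions that vanish on $F$ and have independent differentials at $x$. Hence $F=\Sigma_p$ near $x$.
\end{proof}

Note that $j\geq 1$. Otherwise $F_1=\mu(P_z)$ would be a connected component of $F$, contrary to $y\in J$.

We shrink $U'$ further so that it meets the fiber of $Y'$ over $y$ only along $Z^\circ$. Let $N$ be the normal bundle of $F^\circ$. Let $\widetilde X$ be the blow-up of $X\setminus(F\setminus F^\circ)$ along $F^\circ$, with exceptional divisor $\widetilde D=\PP(N)$. By Lemma~\ref{rank}, the map $U\to\widetilde X$ is \'etale and birational, so we have open immersions
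$$U\subseteq\widetilde X,\qquad D^\circ\subseteq\PP(N).$$
Let $\cK:=T_{D^\circ/F^\circ}$, a bundle of rank $k$. For $z\in Z^\circ$, the bundle $\cO_{\PP(N)}(-1)=\cO(D)$ is trivial on $P_z$. The relative Euler sequence becomes
\begin{equation}\label{euler}
0\to\cO_{P_z}\to N|_{P_z}\to\cK|_{P_z}\to0.
\end{equation}
Define the integer $a$ by $\det\cK|_{P_z}=\cO(-a)$.

\begin{lemma}\label{positive}
We have $a\geq1$. In particular $k\geq 1$.
\end{lemma}

\begin{proof}
The map $\cK|_{P_z}\to T_zZ\otimes\cO_{P_z}$ induced by $d\pi$ is generically injective, because $\mu|_{P_z}$ is generically an immersion. Hence $a\geq0$. Suppose that $a=0$. Then this map is the inclusion of a trivial subbundle. So $\mu|_{P_z}$ is an immersion, and by \eqref{euler} its normal bundle is an iterated extension of trivial bundles, hence trivial. The deformations of $\mu|_{P_z}$ up to reparametrization form a smooth germ of dimension $m$, and the evaluation map of their total space is a local isomorphism. Choose $x\in\mu(P_z)$ with a single preimage in $P_z$. Then no small nontrivial deformation passes through $x$.

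Let $\chi:Y'\to\mathrm{Chow}(X)$ be the morphism $z'\mapsto\mu(P_{z'})$. Since every $P_{z'}$ is the normalization of its image, the above shows that $\chi(z)$ is an isolated point of $\chi(\pi(\mu^{-1}(x)))$. This set is connected by Zariski's main theorem, so it is a single point. For a general hyperplane section $H$ of $\chi(Y')$, the divisor $M=\mu(\pi^{-1}\chi^{-1}H)$ on $X$ therefore misses $x$. It also misses a general fiber of $\varphi$, so it is numerically trivial over $Y$ because $\rho(X/Y)=1$. But $M$ meets $F_1$, since $j\geq1$ implies $\dim\chi(Z)\geq1$. Thus $M|_{F_1}$ is a nonzero effective Cartier divisor which is numerically trivial, a contradiction.
\end{proof}

\subsection{Intersections of limit fibers}
In \cite{Ein85}, a limit of linear spaces is controlled through its normal bundle. Since we do not know that $\mu|_{P_z}$ is an immersion, we work instead on the intersection of two such limits. Let
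$$\cW:=D^\circ\times_{F^\circ}D^\circ.$$
This is a smooth variety of dimension $d+j+2k$. It is proper over $Z^\circ\times Z^\circ$, with fibers $P_z\times_XP_{z'}$.

\begin{proposition}\label{numerics}
We have $m\geq d+2$. If $m=d+2$, then $\cW\to Z^\circ\times Z^\circ$ is dominant, and one of the following holds for all $z\in Z^\circ$:
\begin{enumerate}
\item $k=1$, $j=d$, and $\cK|_{P_z}\cong\cO(-a)$ with $1\leq a\leq d$;
\item $k=d$, $j=a=1$, and $\cK|_{P_z}\cong\Omega^1_{P_z}(1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $B\subseteq P_z\times_XP_{z'}$ be the connected component of the fiber through a general point of $\cW$. We have $z\neq z'$, since $k\geq1$ and $\mu$ is finite on $P_z$. By generic smoothness, $B$ is smooth with trivial normal bundle in $\cW$. Its dimension satisfies
\begin{equation}\label{lower}
b\geq d+j+2k-2(m-1)=(k-1)+(d+2-m).
\end{equation}
The sequences \eqref{euler} for $z$ and $z'$ give two sections $\nu,\nu'$ of $N|_B$. They are independent at every point, because $P_z$ and $P_{z'}$ are disjoint in $\PP(N)$.

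\begin{claim}
The projection $B\to P_z$ is an isomorphism onto a linear subspace.
\end{claim}

\begin{proof}
We may assume $b\geq1$. For $\lambda\in\PP^1$, the section $\nu+\lambda\nu'$ defines a map $\iota_\lambda:B\to\PP(N)$. The set $I$ of those $\lambda$ for which $\iota_\lambda(B)\subseteq D^\circ$ is Zariski open and contains $0$ and $\infty$. By the rigidity lemma, $\iota_\lambda(B)$ lies in a single fiber $P_{z_\lambda}$ for each $\lambda\in I$.

Take $\beta_1,\beta_2\in B$ with distinct images $x_1,x_2\in X$, and let $\ell_\lambda\subset P_{z_\lambda}$ be the line through $\iota_\lambda(\beta_1)$ and $\iota_\lambda(\beta_2)$. The curves $\mu(\ell_\lambda)$ pass through $x_1$ and $x_2$, and have minimal degree in $F$. By bend-and-break (\cite[II.5]{Kol96}) they all coincide with one curve $C$. Each $\ell_\lambda$ is thereby identified with the normalization of $C$. Under this identification $\iota_\lambda(\beta_i)$ is a point over $x_i$, so it does not depend on $\lambda$. The graph of the resulting isomorphism $\ell_0\cong\ell_\infty$ is a curve in $B$ through $\beta_1$ and $\beta_2$, and it maps isomorphically onto a line in $P_z$.

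It follows that the image of the finite map $B\to P_z$ is a linear space $\PP^b$. If $B\to\PP^b$ is \'etale at $\beta_1$, then a line has at most one lift through $\beta_1$. So a general point of $\PP^b$ has a single preimage, and $B\to\PP^b$ is an isomorphism.
\end{proof}

Let $\xi$ be the hyperplane class of $B$. The bundle $T_\cW|_B$ is an extension of the pullback of $T_{D^\circ}|_{P_z}$ by $N|_B/\nu'$. Since $B$ has trivial normal bundle, we obtain $(1+\xi)^{b+1}=(1+\xi)^{d+1}c(N|_B)$, that is,
$$c(N|_B)=(1+\xi)^{-(d-b)}.$$
If $b\geq1$, comparing first Chern classes gives $d-b=a\geq1$. If moreover $b\geq k$, we conclude that $c_k(N|_B)\neq0$. This is impossible, since $N|_B$ has rank $k+1$ and two everywhere independent sections. Hence $b\leq k-1$, and \eqref{lower} yields $m\geq d+2$.

Assume now that $m=d+2$. Then $b=k-1$ and equality holds in \eqref{lower}, which means that $\cW\to Z^\circ\times Z^\circ$ is dominant. Let $z\in Z^\circ$ be arbitrary, and let $\ell\subset P_z$ be a line. The bundle $T_{F^\circ}|_\ell=(T_{D^\circ}/\cK)|_\ell$ is nef of degree $d+1+a$. So the deformations of $\mu(\ell)$ in the normalization of $F_1$ form a family of dimension $(d+j)+(d+a)-2$. Theorem~\ref{cms}(2) gives $a\leq j$, which settles the case $k=1$.

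If $k\geq2$, then $b\geq 1$ and $a=d-b=j$. By Theorem~\ref{cms}(2), the normalization of $F_1$ is $\PP^{d+j}$, and $P_z$ is a linear subspace of it. We get an exact sequence
$$0\to\cK|_{P_z}\to T_zZ\otimes\cO_{P_z}\to\cO_{P_z}(1)^{\oplus j}\to0.$$
It shows that $c_d(\cK|_{P_z})\neq0$, so $k\geq d$. Since $j+k=d+1$, we have $k=d$ and $j=1$, and the sequence is the twisted Euler sequence.
\end{proof}

\begin{corollary}\label{split}
Assume $m=d+2$. Let $z\in Z^\circ$, and let $\Lambda\subseteq P_z$ be a linear subspace of dimension $j$. Then $N|_\Lambda\cong\cO^{\oplus k}\oplus\cO(-a)$, and $\Lambda\to F^\circ$ satisfies the hypotheses of Lemma~\ref{formal}.
\end{corollary}

\begin{proof}
In both cases of Proposition~\ref{numerics} we have $\cK|_\Lambda\cong\cO^{\oplus(k-1)}\oplus\cO(-a)$ with $1\leq a\leq j$, so \eqref{euler} splits on $\Lambda$. Thus $\Sym^iN^*|_\Lambda$ is a sum of bundles $\cO(s)$ with $s\geq0$. For such $s$, the bundles $N|_\Lambda(s)$, $\cK|_\Lambda(s)$ and $T_{D^\circ}|_\Lambda(s)$ have no higher cohomology. The same is then true for $T_{F^\circ}|_\Lambda(s)$.
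\end{proof}

\section{Transversal multisections and a smooth model of the base}\label{key}

We keep the notation and assumptions of Sect.~\ref{geom}, and suppose in addition that $m=d+2$. The arguments below are local over $Y$, so we remove from $Y$ the points of $J$ other than $y$.

\subsection{Statement of the key result}
So far we have no control over $F\setminus F^\circ$. The following theorem provides it.

\begin{theorem}\label{keythm}
There is a smooth admissible model $\overline Y\to Y$, an isomorphism over $Y\setminus\{y\}$, with the following properties:
\begin{enumerate}
\item The reduced fiber $\overline Z$ over $y$ is a smooth prime divisor, and $\cO_{\overline Z}(-\overline Z)$ is ample.
\item The preimage of $\overline Z$ in the $\PP^d$-bundle $\overline X\to\overline Y$ defines the valuation $\ord_{F_1}$.
\end{enumerate}
\end{theorem}

\subsection{Construction of the multisection}
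The model $\overline Y$ will be the normalized blow-up of a valuation ideal of $w$. To compare it with $\widetilde X$, we need enough functions on $Y$.

\begin{proposition}\label{free}
Let $z\in Z^\circ$, and let $q\in\widetilde D$ be a point lying over $\mu(P_z)$. Then there is $f\in\cO_{Y,y}$ with $w(f)>0$ whose pullback generates the ideal $\cO_{\widetilde X}(-w(f)\widetilde D)$ at $q$.
\end{proposition}

\begin{proof}
Choose a linear subspace $\Lambda\subseteq P_z$ of dimension $j$ such that $q$ lies over $\mu(\Lambda)$. By Corollary~\ref{split}, the graded ring
$$R:=\bigoplus_{i\geq0}H^0(\Lambda,\Sym^iN^*|_\Lambda)$$
is a polynomial ring in $k$ variables over a Veronese ring. It is a normal domain of dimension $j+k+1=m$. The morphism $\Tot(N|_\Lambda)\to\Spec R$ is projective and birational, and its fiber over the vertex is the zero section $\Lambda$. Let $\widehat R$ be the completion of $R$ at the vertex, and put $T:=\Tot(N|_\Lambda)\times_{\Spec R}\Spec\widehat R$.

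By Lemma~\ref{formal} and the algebraization of formal morphisms (\cite[Th\'eor\`eme 5.4.1]{EGA}), the map $\Lambda\to F^\circ$ extends to a morphism $g:T\to X$ inducing the identity on normal bundles. In particular, the ideal of $F$ generates the ideal of $\Lambda$ in $T$. So $g$ lifts to
\begin{equation}\label{lift}
\widetilde g:\widetilde T:=\Bl_\Lambda T\to\widetilde X,\qquad\textrm{with}\quad \widetilde g^*\widetilde D=\PP(N|_\Lambda).
\end{equation}
The composition $\varphi\circ g$ induces a local homomorphism $\widehat\cO_{Y,y}\to\widehat R$. It is finite, because the preimage of $y$ in $T$ is supported on $\Lambda$. It is injective, because both rings are domains of dimension $m$. We extend $w$ to $\widehat\cO_{Y,y}$ as the order of vanishing along $Z$.

\begin{claim}
The only extension of $w$ to the fraction field of $\widehat R$ is $\ord_\Lambda$.
\end{claim}

\begin{proof}
Let $v$ be an extension, with valuation ring $\cO_v$. Then $\cO_v\supseteq\widehat R$, so by properness we have a morphism $\Spec\cO_v\to\widetilde T\to\widetilde X$. Its generic point lies over the generic point of $Y$, over which $X$, $X'$ and $\widetilde X$ coincide. Hence there is also a morphism $\Spec\cO_v\to X'$. Its composition with $\pi$ sends the closed point to the generic point of $Z$, since $v$ extends $w$. So this second morphism lands in the open set $U$ shared by $X'$ and $\widetilde X$, and by separatedness it agrees with the first.

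Consequently the center of $v$ on $\widetilde T$ is a subvariety of $\PP(N|_\Lambda)$ dominating $Z$. Both $\PP(N|_\Lambda)$ and $Z$ have dimension $m-1$, so the center is all of $\PP(N|_\Lambda)$. Finally, a local equation of $Z$ vanishes to order one along this divisor by \eqref{lift}.
\end{proof}

Let $r\in R_1$, and let $r^l+\alpha_1r^{l-1}+\dots+\alpha_l=0$ be its minimal equation over the fraction field of $\widehat\cO_{Y,y}$. As this ring is normal, it contains the $\alpha_i$. Fix an extension of $w$ to a normal closure. By the claim, it takes the value $1$ on every conjugate of $r$, whence $w(\alpha_i)\geq i$. Taking homogeneous parts of degree $l$, we find
$$r^l+\overline\alpha_1r^{l-1}+\dots+\overline\alpha_l=0\quad\textrm{in }R,$$
where $\overline\alpha_i\in R_i=H^0(\PP(N|_\Lambda),\cO(i))$ is the part of degree $i$ of $\alpha_i$.

Since $N^*|_\Lambda$ is globally generated, we can choose $r$ not vanishing at a given point of $\PP(N|_\Lambda)$ over $q$. Then some $\overline\alpha_i$ does not vanish at that point. Any $f\in\cO_{Y,y}$ congruent to $\alpha_i$ modulo $\mathfrak m_y^{i+1}$ has the required property.
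\end{proof}

\subsection{Proof of Theorem~\ref{keythm}}
Fix two distinct points $z_1,z_2\in Z^\circ$. For a positive multiple $e$ of the integer $e_0$ in \eqref{embed}, consider the $\mathfrak m_y$-primary ideal
$$\mathfrak a:=\{f\in\cO_{Y,y}\mid w(f)\geq e\}.$$
By Proposition~\ref{free} and quasi-compactness, we can choose $e$ such that $\mathfrak a\cdot\cO_{\widetilde X}=\cO_{\widetilde X}(-e\widetilde D)$ on the preimage $\Omega\subseteq\widetilde X$ of an open neighborhood of $\mu(P_{z_1})\cup\mu(P_{z_2})$.

Let $\overline Y$ be the normalized blow-up of $\mathfrak a$, with relatively ample bundle $\cO_{\overline Y}(1)=\mathfrak a\cdot\cO_{\overline Y}$. Let $\overline Z$ be its reduced fiber over $y$, which is a divisor. We obtain a morphism
$$h:\Omega\to\overline Y,\qquad h^*\cO_{\overline Y}(1)=\cO_\Omega(-e\widetilde D).$$
This formula shows that $h$ is finite on each fiber $\PP(N_x)\subset\Omega$, and that it contracts $P_{z_i}$ to a point $\overline z_i$. By \eqref{embed}, the element $f_0^{e/e_0}$ generates $\cO_{\overline Y}(1)$ at $\overline z_1$ and $\overline z_2$. The functions $f_l/f_0$ are therefore regular at these points and separate them, so $\overline z_1\neq\overline z_2$.

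Let $\Lambda\subseteq P_{z_i}$ be any linear subspace of dimension $j$. The morphism \eqref{lift} lands in $\Omega$. The induced map $\widetilde T\to\overline Y\times_Y\Spec\widehat\cO_{Y,y}$ is proper and dominant, hence surjective. Looking at the fibers over $y$, we see that
\begin{equation}\label{onto}
\PP(N|_\Lambda)\to\overline Z\quad\textrm{is surjective.}
\end{equation}
In particular $\overline Z$ is irreducible.

\begin{claim}\label{dimd}
For every $\zeta\in\overline Z$, there is a point $q\in h^{-1}(\zeta)$ at which $h^{-1}(\zeta)$ has dimension $d$.
\end{claim}

\begin{proof}
Choose $i$ with $\zeta\neq\overline z_i$, and write $P=P_{z_i}$. The preimage $\Xi\subseteq\PP(N|_P)$ of $\zeta$ is finite over $P$. Suppose that some component of $\Xi$ dominates $P$, and let $\Xi'$ be its normalization. The tautological subbundle of $N|_{\Xi'}$ is numerically trivial. By Proposition~\ref{numerics}, the bundle $\cK|_P$ is semistable of negative slope, and so is its pullback by the finite map $\Xi'\to P$. Hence the tautological subbundle maps to zero in $\cK|_{\Xi'}$, and it coincides with the trivial subbundle in \eqref{euler}. This says that $\zeta=\overline z_i$, a contradiction.

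We can therefore choose $\Lambda\subseteq P$ not contained in the image of $\Xi$. Since $N|_\Lambda\cong\cO^{\oplus k}\oplus\cO(-a)$, a curve of $\cO(1)$-degree zero in $\PP(N|_\Lambda)$ lies in a section $\Lambda\times\{u\}$ of $\PP(\cO^{\oplus k})$. Such a section is contracted by $h$, and by the choice of $\Lambda$ its image is not $\zeta$. Thus the fiber of \eqref{onto} over $\zeta$ is finite and nonempty.

Let $q\in\widetilde D$ be the image of a point of this fiber. The varieties $\PP(N|_\Lambda)$ and $\widetilde D$ are smooth, and their dimensions differ by $d$. So a component of $h^{-1}(\zeta)$ through $q$ of dimension greater than $d$ would have a positive-dimensional preimage in $\PP(N|_\Lambda)$. Hence $\dim_qh^{-1}(\zeta)\leq d$, and the opposite inequality is automatic.
\end{proof}

\begin{claim}
The model $\overline Y$ is admissible.
\end{claim}

\begin{proof}
Let $Y''$ be a smooth admissible model dominating $\overline Y$. For $z\in Y''$, let $Q_z\subset X$ be the image of the fiber over $z$, an irreducible variety of dimension $d$. The fiber over $\zeta\in\overline Z$ of the main component of $X\times_Y\overline Y$ is the union of the $Q_z$ with $z$ lying over $\zeta$. It suffices to show that these all coincide.

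Take $q$ as in Claim~\ref{dimd}. Near $q$ the map $h$ is equidimensional, and $\overline Y$ is normal, so $h$ is open there in the classical topology. Let $\Phi$ be a small neighborhood of $q$ in $h^{-1}(\zeta)$. Its image in $X$ has dimension $d$, because $h$ is finite on the fibers of $\Omega\to X$.

Given $z$ over $\zeta$, choose general points $y_s\in Y$ converging to $z$ in $Y''$, and hence to $\zeta$ in $\overline Y$. By openness, every point of $\Phi$ is a limit of points of $h^{-1}(y_s)\subseteq Q_{y_s}$. Thus $Q_z$ contains the image of $\Phi$, and so it equals the Zariski closure of that image. This does not depend on $z$.
\end{proof}

Let $\overline X\to\overline Y$ be the corresponding equidimensional family. The map $\Omega\to X\times_Y\overline Y$ is quasi-finite and birational onto the main component. By Zariski's main theorem, it identifies $\Omega$ with an open subset of $\overline X$. This subset is smooth and meets the fiber over every point of $\overline Z$. By \eqref{smoothbase} and Theorem~\ref{hn}, $\overline Y$ is smooth and $\overline X\to\overline Y$ is a $\PP^d$-bundle.

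The scheme-theoretic preimage of $\overline Z$ in $\Omega$ is then reduced, so it equals the smooth divisor $\widetilde D\cap\Omega$. This proves that $\overline Z$ is smooth, and it proves (2). Finally, $\cO_{\overline Y}(-e\overline Z)=\cO_{\overline Y}(1)$ is ample on $\overline Z$. \qed

\section{Classification of the jumping fibers}\label{final}

\subsection{Relative Picard number one}

\begin{proposition}\label{elementary}
Assume that $J$ is finite, $\rho(X/Y)=1$ and $m=d+2$. Then over each $y\in J$, the morphism $\varphi$ is formally isomorphic to {\rm (I)} or {\rm (II)}. In particular $Y$ is smooth at $y$.
\end{proposition}

\begin{proof}
We take for $Y'$ the model given by Theorem~\ref{keythm}, and drop the bars from the notation. Then $F=\mu(D)$ is irreducible, and Lemma~\ref{rank} applies with $U'=Y'$. The branch $\Sigma_p$ is locally constant as $p$ moves in a fiber of $\mu$, and these fibers are connected. Since $\mu$ is proper, it follows that $F$ is smooth. The map $X'\to\Bl_FX$ is proper, \'etale and birational, hence an isomorphism. Thus $D=\PP(N)$ is a projective bundle over both $F$ and $Z$. The ample bundle $\eta:=\cO_Z(-Z)$ pulls back to $\cO_{\PP(N)}(1)$.

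The lines in the fibers of $\PP(N)\to F$ map to a proper family of rational curves $\gamma\subset Z$ with $\eta\cdot\gamma=1$. By the dominance in Proposition~\ref{numerics}, two general points of $Z$ are joined by such a curve. Hence $\rho(Z)=1$ by \cite[IV.3.13.3]{Kol96}. Moreover a general $\gamma$ is very free, so $-K_Z\cdot\gamma\geq\dim Z+1$. By the Kobayashi--Ochiai theorem \cite{KO73},
$$(Z,\eta)\cong(\PP(V),\cO(1)),\qquad\dim V=m.$$
The sections of $\eta$ generate $N^*$. So they define a morphism $\psi:F\to\Gr(k+1,V)$ with $N=\psi^*\cS$.

\begin{claim}
The morphism $\psi$ is an isomorphism.
\end{claim}

\begin{proof}
We have $\rho(D)=2$, so $\rho(F)=1$. As $a\neq0$, the map $\psi$ is not constant, and hence it is finite. In both cases of Proposition~\ref{numerics} we have $\dim F=d+j=(k+1)j=\dim\Gr(k+1,V)$. It remains to see that the fibers of $\psi$ are connected.

Let $W=\psi(x)$. The points of $\psi^{-1}(W)$ correspond to the sections of $D\to Z$ over $\PP(W)$ that are contracted by $\mu$. Since $Z$ is a projective space, $D=\PP(\cE)$ for a vector bundle $\cE$ on $Z$. Twist $\cE$ so that $\cO_{\PP(\cE)}(1)$ is trivial on the section $\PP(N_x)$. Then $-\mu^*K_X|_D=\cO_{\PP(\cE)}(d+1)$. So $\cE^*$ is nef, and the contracted sections are given by the trivial line subbundles of $\cE|_{\PP(W)}$. By nefness of $\cE^*$, a nonzero section of $\cE|_{\PP(W)}$ vanishes nowhere. Thus $\psi^{-1}(W)$ is the image of the projective space $\PP(H^0(\cE|_{\PP(W)}))$, and it is connected.
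\end{proof}

We conclude that $(F,N)\cong(\Gr(c,V),\cS)$ with $c=k+1\in\{2,m-1\}$. For $i\geq1$, the bundle $T_F\otimes\Sym^i\cS^*$ is a sum of globally generated irreducible homogeneous bundles. The bundle $\cS\otimes\Sym^i\cS^*$ is the sum of $\Sym^{i-1}\cS^*$ and the Schur functor of $\cS^*$ of weight $(i,0,\dots,0,-1)$. By Bott's theorem, none of these has higher cohomology.

Lemma~\ref{formal}, applied to the identity of $F$, now gives an isomorphism between the completions of $\Tot(\cS)$ and $X$ along $F$. By the theorem on formal functions, it induces a compatible isomorphism $\widehat\cO_{Y,y}\cong\widehat\cO_{V,0}$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}
The hypothesis reads $m\leq d+2$. We argue by induction on $m$, and for fixed $m$ on $\rho(X/Y)$. There is nothing to prove if $J=\emptyset$, which is the case for $m\leq1$.

The restriction of $\varphi$ over a general very ample divisor of $Y$ is again a fibration of maximal length, with the same $d$. By induction it has no jumping fibers. Hence $J$ is finite. If $\rho(X/Y)=1$, we conclude by Propositions~\ref{numerics} and \ref{elementary}.

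Suppose that $\rho(X/Y)\geq2$. The deformations of a line $\ell$ in a general fiber form an unsplit covering family of anticanonical degree $d+1$. The cone $\overline{\mathrm{NE}}(X/Y)$ is polyhedral, so it has an extremal ray not containing $[\ell]$. The contraction $X\to X_1$ of this ray is birational, since it contracts no curve in a general fiber of $\varphi$. Its length $\lambda$ is at least $d+1$.

Let $G$ be a component of a nontrivial fiber of $X\to X_1$, contained in a component $E$ of the exceptional locus. The Ionescu--Wi\'sniewski inequality (\cite[Theorem 1.1]{Wis91a}) states that
$$\dim E+\dim G\geq n+\lambda-1.$$
The curves in $G$ are numerically independent from $\ell$. By \cite[Lemma 5.4]{ACO04}, the deformations of $\ell$ meeting $G$ therefore sweep out a set of dimension at least $\dim G+d$. This set lies in a fiber of $\varphi$, so $\dim G\leq m-1\leq d+1$. Together these inequalities force
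$$m=d+2,\qquad\dim E=n-1,\qquad\dim G=\lambda=d+1.$$
A divisorial extremal contraction whose nontrivial fibers all have dimension equal to its length is a smooth blow-up (\cite[Theorem 5.1]{AO02}). Thus $X_1$ is smooth, and $X$ is its blow-up along a smooth subvariety $M$ of dimension $d$.

The divisor $E$ lies over a point $y\in J$, so $E\cdot\ell=0$. A deformation of $\ell$ that meets $E$ is thus contained in $E$. Hence $E$ carries two numerically independent unsplit covering families of rational curves: these deformations, and the lines in the fibers of $E\to M$. Their $(-K_E)$-degrees are $d+1$ and $d+2$, and $\dim E=2d+1$. By Occhetta's characterization of products of projective spaces (\cite[Theorem 1.1]{Occ06}), these conditions imply $E\cong\PP^{d+1}\times\PP^d$. It follows that $M\cong\PP^d$ and $\cO_E(E)\cong\cO(-1,0)$, so $M$ has trivial normal bundle.

In particular $-K_{X_1}|_M=\cO(d+1)$. For a curve $C\not\subset M$ in $X_1$, with strict transform $\widetilde C$, we have
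\begin{equation}\label{strict}
-K_{X_1}\cdot C=-K_X\cdot\widetilde C+(d+1)\,E\cdot\widetilde C.
\end{equation}
The cone $\overline{\mathrm{NE}}(X_1/Y)$ is the image of $\overline{\mathrm{NE}}(X/Y)$, so it is spanned by finitely many curves. It follows that $X_1\to Y$ is a fibration of maximal length, and the induction hypothesis applies to it.

Suppose that its fiber over $y$ is a jumping fiber. In each of the three models, the central fiber is connected by chains of rational curves of anticanonical degree $d+1$. One of these curves then meets $M$ without being contained in it, and \eqref{strict} gives $-K_X\cdot\widetilde C\leq0$, which is absurd. So $X_1\to Y$ is a $\PP^d$-bundle over a smooth neighborhood of $y$, and $M$ is its fiber over $y$. Hence $\varphi$ is of type (III) over $y$, and it agrees with $X_1\to Y$ elsewhere. \qed

\medskip

It remains to deduce the two corollaries.

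\begin{proof}[Proof of Corollary~\ref{corb}]
For $m\leq d+2$ this is contained in Theorem~\ref{main}. Otherwise, let $Y_1\subset Y$ be the intersection of $m-d-2$ general very ample divisors. The restriction of $\varphi$ over $Y_1$ is a fibration of maximal length over a base of dimension $d+2$. By Theorem~\ref{main}, the set $J\cap Y_1$ is finite and the fibers over it are as listed, which gives (2). Moreover $Y_1$ is smooth, so $Y$ is smooth along $Y_1$. This gives (1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corc}]
Let $F$ be any fiber of $\varphi$. By Theorem~\ref{main}, the class of $-K_X|_F$ is divisible by $d+1$. Choose a Stein neighborhood $\Delta$ of $\varphi(F)$ whose preimage retracts onto $F$. Since $R^i\varphi_*\cO_X=0$ for $i>0$, the exponential sequence gives $\mathrm{Pic}(\varphi^{-1}(\Delta))\cong H^2(F,\mathbb Z)$. The first assertion follows.

Relative very ampleness can be checked after completing at a point of $Y$, and it is clear outside $J$. In each of the three models, the normal bundle $N$ of the central fiber satisfies $H^1(F,\Sym^iN^*)=0$ for all $i\geq1$. A line bundle on the completion is therefore determined by its restriction to $F$. So $L$ corresponds to the relatively very ample bundle $\cO(1)$ in (I) and (II), and to $\cO(1,1)$ in (III).
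\end{proof}

\end{document}
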